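# The chromatic number of ℝⁿ is at least (1+√2−o(1))ⁿ, and the exact growth rate for spheres of radius at most √3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\chi(\mathbb R^n)\ge(1+\sqrt2-o(1))^n$. The best previous lower bound had base $2$, and the best upper bound has base $3\sqrt3/2=2.598\ldots$. We also prove that the sphere of fixed radius $r$ in $\mathbb R^n$ has chromatic number $(2r+o(1))^n$ for $1/2<r\le\sqrt3/2$. This range of radii is best possible. The colourings are arbitrary, with no measurability assumption.

## 1. Introduction

For $X\subset\mathbb R^n$, let $\chi(X)$ be the least number of colours in a colouring of $X$ with no monochromatic pair at distance 1. Let $\iota(X)$ be the infimum of the independence ratios of finite unit distance graphs in $X$, so that $\chi(X)\ge1/\iota(X)$. Let $m_1(\mathbb R^n)$ be the supremum of the upper densities of measurable sets avoiding distance 1. Averaging over translations gives $m_1(\mathbb R^n)\le\iota(\mathbb R^n)$. Write $S^{n-1}(r)$ for the sphere of radius $r$ in $\mathbb R^n$.

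### Previous results

**Euclidean space.** Erdős asked for the exponential growth rate of $\chi(\mathbb R^n)$. Frankl and Wilson [8] proved that the growth is exponential. For a long time the best bases were $1.239\ldots$ from below (Raigorodskii [17]) and $3$ from above (Larman and Rogers [13]). For measurable colourings, Bachoc, Passuello and Thiery [1] obtained the lower base $1.268\ldots$. In 2026 Davies [5] proved
$$(2+o(1))^n\le\chi(\mathbb R^n)\le\big(\tfrac{3\sqrt3}{2}+o(1)\big)^n,$$
together with the same bounds for $1/m_1(\mathbb R^n)$. The upper base is also due to Hoffman; see [6]. Davies conjectured that one of the two bases is tight.

**Spheres.** Lovász [14] proved $\chi(S^{n-1}(r))\ge n$ for $r>1/2$. Cherkashin and Voronov [4] proved Simmons' conjecture that $\chi(S^2(r))\ge4$ for $r>1/2$. Thus a small two-dimensional sphere is optimally coloured by cutting it into pieces of small diameter.

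In high dimension, colouring by caps of diameter less than 1 gives $\chi(S^{n-1}(r))\le(2r+o(1))^n$ (Rogers [19]). For $r>\sqrt3/2$, Bikeev, Voronov and Raigorodskii [2] improved this base to
$$\tfrac{3\sqrt3}{2}\big(1-\tfrac1{4r^2}\big)<2r. \tag{1}$$
Exponential lower bounds for each fixed $r>1/2$ are due to Raigorodskii [18], with improvements in [12, 20]. To our knowledge, the growth rate was not known for any $r>1/2$. For *measurable* colourings and $r=1/\sqrt2$, it was determined by Ibiapina, Gomes, Pio, Belo and Ferreira [9], who proved the double-cap conjecture.

### New results

**Theorem 1.** *We have $m_1(\mathbb R^n)\le\iota(\mathbb R^n)\le(1+\sqrt2-o(1))^{-n}$. In particular,*
$$\chi(\mathbb R^n)\ge(1+\sqrt2-o(1))^n=(2.414\ldots-o(1))^n .$$

This rules out the lower alternative in Davies' conjecture.

For $r>1/2$, put
$$t=1-\frac1{2r^2}\in(-1,1),\qquad 
b(r)=\begin{cases}2r,& r\le\sqrt3/2\quad(t\le1/3),\\ \sqrt t+\sqrt{1+t},& r\ge\sqrt3/2\quad(t\ge1/3).\end{cases}$$

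**Theorem 2.** *For each fixed $r>1/2$,*
$$\chi(S^{n-1}(r))\ge 1/\iota(S^{n-1}(r))\ge(b(r)-o(1))^n .$$
*Consequently,*
$$\lim_{n\to\infty}\chi(S^{n-1}(r))^{1/n}=2r\quad\text{if and only if}\quad r\le\sqrt3/2 .$$

For every larger radius, the upper base (1) is less than $1.077\,b(r)$. For the unit sphere the two bases are $1.931\ldots$ and $1.948\ldots$.

Both theorems follow from a density bound and a transfer theorem. Let $S=S^{n-1}(1)$, with uniform probability measure $\sigma$. Call $A\subset S$ *$t$-avoiding* if $x\cdot y\ne t$ for all $x,y\in A$. Equivalently, $rA$ avoids distance 1. Let $\mu_n(t)$ be the supremum of the measures of measurable $t$-avoiding sets.

**Theorem 3.** $\limsup_{n\to\infty}\mu_n(t)^{1/n}\le1/b(r)$.

**Theorem 4.** *If $n\ge35$ is odd and $r'>r$, then $\iota(S^{n+5}(r'))\le\mu_n(t)$.*

The case $t=0$ of Theorem 3 follows from [9]. Theorem 4 is a spherical counterpart of Davies' theorem [5] that $\iota(\mathbb R^n)=m_1(\mathbb R^n)$ for $n\ge4$. We use neither result.

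*Proof of Theorems 1 and 2.* Fix $r'>r>1/2$. For large $d$, the sphere $S^{d-1}(r')$ contains $S^{n+5}(r')$, where $n$ is the odd member of $\{d-6,d-7\}$. Theorems 3 and 4 give
$$\limsup_{d\to\infty}\iota(S^{d-1}(r'))^{1/d}\le1/b(r).$$
Let $r\uparrow r'$ and use the continuity of $b$. This gives the lower bound in Theorem 2. The second assertion of Theorem 2 follows from Rogers' bound and (1). Theorem 1 follows because $b(r)\to1+\sqrt2$ as $r\to\infty$. ∎

### The idea

Suppose a subset of $\mathbb R^n$ consists of blocks of diameter less than 1, at mutual distances greater than 1. By the isodiametric and Brunn–Minkowski inequalities, the $s$-neighbourhood of a block has at least $(1+2s)^n$ times its volume. For $s=1/2$ the neighbourhoods are disjoint, which gives density at most $2^{-n}$; see [11]. For fixed $s<1/\sqrt2$ they still overlap with bounded multiplicity, as in Blichfeldt's packing bound [3]. This gives the base $1+\sqrt2$.

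A general distance-avoiding set has no such blocks, and the main task is to construct a substitute. We replace points by probability distributions on the set that have small covariance. The inner products of their barycentres avoid an interval whose length is *independent of the dimension*. The barycentres therefore split into clusters, and each cluster satisfies an isodiametric inequality.

We expand the clusters in small steps. When too many collide, we average their distributions. Averaging shortens the barycentres by a fixed amount, so it happens only boundedly many times.

## 2. Two estimates for avoiding sets

Averaging over great subspheres gives $\mu_{n+1}(t)\le\mu_n(t)$. So we assume from now on that $n=2k+3$ is odd, with $k\ge1$. Put $\alpha=\frac12\arccos t$, so that $\sin^2\alpha=(1-t)/2$ and $\sin\alpha=1/(2r)$.

The inner product of two independent uniform points of $S$ has density $w(s)=c_n(1-s^2)^k$, where $c_n\le\sqrt n$. Let $P_j$ be the orthogonal polynomials for $w$, normalised by $P_j(1)=1$.

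For $f\ge0$ in $L^2(S)$ with spherical harmonic components $f_j$, put
$$\nu_f(s)=w(s)\sum_{j\ge0}\|f_j\|_2^2\,P_j(s).$$
By the Funk–Hecke formula, $\nu_f$ is the density of $x\cdot y$ under the measure $f(x)f(y)\,d\sigma(x)\,d\sigma(y)$.

Rodrigues' formula reads
$$(1-s^2)^kP_j(s)=\frac{(-1)^jk!}{2^j(j+k)!}\,\frac{d^j}{ds^j}(1-s^2)^{j+k}.$$
The $k$-th derivative of this function is $(-2)^kk!$ times the Legendre polynomial of degree $j+k$. Legendre polynomials are bounded by 1 in absolute value on $[-1,1]$. The derivatives of order less than $k$ vanish at $s=1$. Hence the series for $\nu_f$ converges in $C^k[-1,1]$, and
$$|\nu_f^{(k)}|\le c_n2^kk!\,\|f\|_2^2,\qquad \nu_f^{(i)}(1)=0\quad(0\le i<k). \tag{2}$$

**Lemma 5.** *Let $A\subset S$ be compact and $t$-avoiding, and let $f\ge0$ in $L^2(S)$ vanish off $A$. For every $h>0$,*
$$\iint_{|x\cdot y-t|\le h}f(x)f(y)\,d\sigma\,d\sigma\le c_n(2h)^{k+1}\|f\|_2^2. \tag{3}$$
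*Moreover,*
$$\iint_{x\cdot y>t}f(x)f(y)\,d\sigma\,d\sigma\le4c_n(\sin\alpha)^{n-3}\|f\|_2^2. \tag{4}$$

*Proof.* By compactness, $\nu_f$ vanishes on a neighbourhood of $t$. Taylor's theorem and (2) give $\nu_f(s)\le c_n(2|s-t|)^k\|f\|_2^2$, which implies (3).

Let $T$ be the monic Chebyshev polynomial of degree $k$ for $[t,1]$. On that interval $|T|\le2((1-t)/4)^k$. Integrate by parts $k$ times. All boundary terms vanish, so
$$k!\int_t^1\nu_f=(-1)^k\int_t^1\nu_f^{(k)}\,T\le 4c_n\,k!\Big(\frac{1-t}2\Big)^k\|f\|_2^2 .$$
This is (4). ∎

## 3. Proof of Theorem 3

Distances and diameters on $S$ are angular in this section. The symbol $|\cdot|$, applied to a vector, is the Euclidean norm.

### 3.1 States

Let $A\subset S$ be compact and $t$-avoiding. A *state* is a bounded probability density $p$ with respect to $\sigma$ that vanishes off $A$. Its barycentre and largest directional variance are
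$$m(p)=\int x\,p(x)\,d\sigma(x),\qquad v(p)=\max_{|e|=1}\int\big(e\cdot(x-m(p))\big)^2p(x)\,d\sigma(x).$$

**Lemma 6.** *Fix $K\ge1$, put $\gamma=1/(16K^4)$, and let $n$ be large in terms of $K$. Let $p,q$ be states with $p,q\le K^n$ and $v(p),v(q)\le\gamma^2/4$. Then*
$$|m(p)\cdot m(q)-t|>\gamma .$$
*If $m(p)\cdot m(q)>t$, then independent samples $X\sim p$ and $Y\sim q$ satisfy $\mathbb P(X\cdot Y>t)\ge1/2$.*

*Proof.* Write
$$X\cdot Y-m(p)\cdot m(q)=(X-m(p))\cdot Y+m(p)\cdot(Y-m(q)).$$
The two terms on the right are orthogonal in $L^2$. Their second moments are at most $v(p)$ and $v(q)$. By Chebyshev's inequality,
$$\mathbb P\big(|X\cdot Y-m(p)\cdot m(q)|\le\gamma\big)\ge1/2. \tag{5}$$
If $|m(p)\cdot m(q)-t|\le\gamma$, then (5) and (3), with $f=1_A$ and $h=2\gamma$, give
$$\tfrac12\le K^{2n}c_n(4\gamma)^{(n-1)/2}=c_nK^22^{1-n}.$$
This is false for large $n$. The last assertion now follows from (5). ∎

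The next lemma is an elementary form of correlation rounding; compare [16].

**Lemma 7.** *For each $\eta\in(0,1)$ there is $c(\eta)\in(0,1)$ with the following property. For every random vector $X$ in the unit ball of any Euclidean space, there is an event of probability at least $c(\eta)$, conditioned on which $\operatorname{Var}(e\cdot X)\le\eta$ for every unit vector $e$.*

*Proof.* Let $m=\mathbb EX$, and suppose $U=e\cdot(X-m)$ has variance greater than $\eta$. Since $|U|\le2$ and $\mathbb EU=0$, we have $\mathbb EU_+=\mathbb EU_-\ge\eta/4$. So both events $\{U>0\}$ and $\{U\le0\}$ have probability at least $\eta/8$. On each of them, the conditional mean $m'$ of $X$ satisfies $|m'-m|\ge\eta/4$.

The vector $m$ is a convex combination of the two conditional means. Hence one of them has $(m'-m)\cdot m\ge0$, and so $|m'|^2\ge|m|^2+\eta^2/16$. Condition on that event and repeat. There are at most $16/\eta^2$ steps, so $c(\eta)=(\eta/8)^{16/\eta^2}$ works. ∎

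### 3.2 Constants and discretisation

Define $\tau\in(0,\pi/2)$ by $\cos^2\tau=\max(\sin^2\alpha,\,t)$. Then
$$\alpha+\tau\le\frac\pi2,\qquad\cos^2\tau\ge t,\qquad\frac{\sin(\alpha+\tau)}{\sin\alpha}=b(r). \tag{6}$$
Indeed, if $t\le1/3$ then $\alpha+\tau=\pi/2$. If $t\ge1/3$, the quotient equals $\cos\tau+\sin\tau\cot\alpha=\sqrt t+\sqrt{1+t}$.

Fix $0<\rho<\tau/4$. Choose the following constants in order. None of them depends on $n$.

* Choose $K\ge4$ such that, for every $n$, the sphere $S$ can be partitioned into at most $(K/4)^n$ sets of diameter at most $\rho$.
* Put $\gamma=1/(16K^4)$, $J=\lceil4/\gamma^2\rceil$, $\eta=\gamma^2/(4J+8)$, $c=c(\eta)$ and $L=\lceil2/c\rceil$.
* Choose an integer $I$ so large that $\varepsilon=(\tau-4\rho)/I$ satisfies $2J\varepsilon\le\rho$.

Let $V(\beta)$ be the measure of a cap of radius $\beta$. For $0<\beta\le\pi/2$ we have $V(\beta)^{1/n}\to\sin\beta$. The function $V$ is log-concave, because it is the distribution function of a density proportional to the log-concave function $\sin^{n-2}$. Put
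$$\beta_i=\alpha+\rho+i\varepsilon,\qquad
\lambda_i=\Big\lfloor\frac{V(\beta_{i+1})}{L\,V(\beta_i)}\Big\rfloor,\qquad
\Lambda_i=\lambda_0\cdots\lambda_{i-1},\quad\Lambda_0=1 .$$
Note that $\beta_I=\alpha+\tau-3\rho<\pi/2$. For large $n$ the integers $\lambda_0,\dots,\lambda_{I-1}$ are positive, and
$$\Lambda_I^{1/n}\longrightarrow\frac{\sin\beta_I}{\sin\beta_0}. \tag{7}$$
For large $n$ we also have $8c_n(\sin\alpha)^{n-3}\le V(\beta_0)$. Since $\Lambda_i\le V(\beta_i)/V(\beta_0)$, it follows that
$$8c_n(\sin\alpha)^{n-3}\Lambda_i\le V(\beta_i)\qquad(0\le i\le I). \tag{8}$$

Let $n$ be large in terms of these constants. Let $A_0\subset S$ be a compact $t$-avoiding set of measure $\delta\ge3^{-n}$. We shall prove
$$\delta\le(2/c)^{I+J+1}\Lambda_I^{-1}. \tag{9}$$
By inner regularity and (7), this gives
$$\limsup_{n\to\infty}\mu_n(t)^{1/n}\le\max\Big(\frac13,\ \frac{\sin(\alpha+\rho)}{\sin(\alpha+\tau-3\rho)}\Big).$$
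Theorem 3 then follows from (6) on letting $\rho\to0$, since $b(r)<3$.

Choose $\zeta>0$ so small that $\zeta^2\le\eta$, that $2(I+2J)\zeta<\rho$, and that the closed $\zeta$-neighbourhood $A$ of $A_0$ is still $t$-avoiding. All states below are supported on this set $A$. With $\varepsilon'=\varepsilon+2\zeta$, we have
$$2\rho+(I+2J)\varepsilon'<\tau. \tag{10}$$

Partition $S$ into finitely many Borel cells of equal measure $1/N$ and diameter at most $\zeta$. For example, $\sigma$ is a product measure in spherical coordinates, and one can cut each coordinate into many intervals of equal measure. Choose one point in each cell, and let $Z$ be the set of these $N$ points.

For $E\subset Z$, let $\Gamma(E)$ be the set of points of $Z$ within distance $\varepsilon'$ of $E$. We claim that, for $i<I$,
$$|E|\le N\,V(\beta_i)\quad\Longrightarrow\quad|\Gamma(E)|\ge L\lambda_i|E|. \tag{11}$$
For nonempty $E$, write $|E|=NV(\beta)$ with $0<\beta\le\beta_i$. By the spherical isoperimetric inequality, the $\varepsilon$-neighbourhood of the union of the cells of $E$ has measure at least $V(\beta+\varepsilon)$. Every cell meeting this neighbourhood has its chosen point in $\Gamma(E)$. By log-concavity,
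$$\frac{|\Gamma(E)|}{|E|}\ge\frac{V(\beta+\varepsilon)}{V(\beta)}\ge\frac{V(\beta_{i+1})}{V(\beta_i)}\ge L\lambda_i .$$

### 3.3 Configurations

An *$(i,j)$-configuration* is a set $B\subset Z$ together with states $p_z$, $z\in B$, satisfying the following conditions. We write $m_z=m(p_z)$.

* **(C1)** $|B|\ge(c/2)^{i+j+1}\Lambda_i\,\delta N$.
* **(C2)** $N^{-1}\sum_{z\in B}p_z\le\Lambda_i$ everywhere on $S$.
* **(C3)** $p_z\le K^n$ and $v(p_z)\le(j+2)\eta$ for each $z\in B$.
* **(C4)** Each $p_z$ is supported within distance $2\rho+(i+2j)\varepsilon'$ of $z$.
* **(C5)** $|m_z|^2\le1-j\gamma^2/4$ for each $z\in B$.

By (C1) the set $B$ is nonempty, so (C5) forces $j\le J$. Since $|B|\le N$, the existence of a configuration with $i=I$ implies (9).

**Pooling.** We use the following operation twice. Suppose we have disjoint groups $G\subset Z$, each of diameter at most $d$, with a state at each of their points. Apply Lemma 7 to $m_z$ for a uniform $z\in G$. It gives a subset $G'\subset G$ with $|G'|\ge c|G|$, on which the barycentres have variance at most $\eta$ in every direction. Keep only the points of the sets $G'$, and give every point of $G'$ the state
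$$\bar p=\frac1{|G'|}\sum_{z\in G'}p_z .$$
This operation has three properties.

* Neither the pointwise sum of the states nor their largest supremum increases.
* The largest value of $v$ increases by at most $\eta$, by the law of total variance.
* The largest distance between a point $z$ and a point of the support of its state increases by at most $d$.

**Lemma 8.** *A $(0,0)$-configuration exists.*

*Proof.* Let $B_0$ consist of the points of $Z$ whose cells meet $A_0$. Then $|B_0|\ge\delta N$, and these cells lie in $A$. Give each $z\in B_0$ the uniform state on its cell. These states satisfy $N^{-1}\sum p_z\le1$ and $v(p_z)\le\zeta^2\le\eta$.

Split $B_0$ into at most $(K/4)^n$ groups of diameter at most $\rho$. Discard the groups with fewer than $\frac12|B_0|(K/4)^{-n}$ points. At least half of $B_0$ remains. Pool the remaining groups. The cells are disjoint, so each new state satisfies
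$$\bar p\le\frac N{|G'|}\le\frac{2(K/4)^n}{c\,\delta}\le\frac2c\Big(\frac{3K}4\Big)^n\le K^n$$
for large $n$. The rest of (C1)–(C4) follows from the properties of pooling, and (C5) is automatic for $j=0$. ∎

**Lemma 9.** *If an $(i,j)$-configuration exists and $i<I$, then an $(i+1,j)$-configuration or an $(i,j+1)$-configuration exists.*

*Proof.* Join $z,z'\in B$ when $|m_z-m_{z'}|\le\gamma$. Call the connected components of this graph *clusters*.

*Step 1: clusters are small.* Since $j\le J$, condition (C3) shows that Lemma 6 applies to every pair of our states. Thus no inner product $m_z\cdot m_{z'}$ lies in $[t-\gamma,t+\gamma]$.

By (C4) and (10), $m_z\cdot z>\cos\tau>0$. Hence $m_z\cdot m_z>\cos^2\tau\ge t$. Fix $z$, and move $z'$ along a path in the graph starting at $z$. At each step $m_z\cdot m_{z'}$ changes by at most $\gamma$, so it cannot cross the excluded interval. Therefore $m_z\cdot m_{z'}>t$ whenever $z$ and $z'$ lie in the same cluster.

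For a cluster $C$, put $f=N^{-1}\sum_{z\in C}p_z$. Then $\int f=|C|/N$, and $f\le\Lambda_i$ by (C2). Lemma 6 and (4) give
$$\frac12\Big(\frac{|C|}N\Big)^2\le\iint_{x\cdot y>t}f(x)f(y)\,d\sigma\,d\sigma\le4c_n(\sin\alpha)^{n-3}\Lambda_i\,\frac{|C|}N .$$
By (8),
$$|C|\le N\,V(\beta_i). \tag{12}$$

*Step 2: pool or expand.* A *crowd* is a set of $L$ points of $B$, from $L$ different clusters, with diameter at most $2\varepsilon'$. Take a maximal family of disjoint crowds.

Suppose first that the family covers at least half of $B$. Pool these crowds. At least $c|B|/2$ points remain, and (C1)–(C4) hold for $(i,j+1)$. Each retained set $G'$ has $g\ge cL\ge2$ points, whose barycentres are more than $\gamma$ apart. Hence
$$|m(\bar p)|^2=\frac1g\sum_{z\in G'}|m_z|^2-\frac1{2g^2}\sum_{z,z'\in G'}|m_z-m_{z'}|^2\le1-\frac{j\gamma^2}4-\frac{\gamma^2}4 .$$
So (C5) holds too, and we have an $(i,j+1)$-configuration.

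Otherwise, the set $B^*$ of uncovered points has $|B^*|\ge|B|/2$ and contains no crowd. Let $E\subset B^*$. A point of $Z$ lies in $\Gamma(E\cap C)$ for fewer than $L$ clusters $C$, since otherwise $E$ would contain a crowd. By (11) and (12),
$$L\,|\Gamma(E)|\ge\sum_C|\Gamma(E\cap C)|\ge L\lambda_i|E| .$$
Apply Hall's theorem with $\lambda_i$ copies of each point of $B^*$. It gives disjoint sets $H_z\subset\Gamma(\{z\})$ of size $\lambda_i$, one for each $z\in B^*$.

Replace $B$ by $\bigcup_zH_z$, and give every point of $H_z$ the state $p_z$. The new set has at least $\lambda_i|B|/2$ points. The new sum of states is at most $\lambda_i$ times the old one. The distance in (C4) grows by at most $\varepsilon'$, and (C3) and (C5) are unaffected. This is an $(i+1,j)$-configuration. ∎

Start from Lemma 8 and apply Lemma 9 repeatedly. Since $j$ cannot exceed $J$, we reach $i=I$. This proves (9), and hence Theorem 3. ∎

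## 4. Proof of Theorem 4

In this section the odd integer $n\ge35$ is fixed, and $\mu=\mu_n(t)$. The constants of Section 3 are no longer in use. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from a real number $x$ to $\mathbb Z$. Constants implied by $\ll$ depend only on $n$.

We lift the lattice points of a thin shell to a sphere and count edges by the circle method. For related arithmetic treatments of distances in flat space, see [15, 5]. We use three classical facts (see [10]).

* **Large sieve.** If the points $\xi_i\in\mathbb R/\mathbb Z$ are $\Delta$-separated, then
$$\sum_i\Big|\sum_{|y|\le P}g(y)e(\xi_iy)\Big|^2\le(2P+1+\Delta^{-1})\sum_{|y|\le P}|g(y)|^2 .$$
* **Gauss sums.** If $\gcd(a,q)=1$ and $l\in\mathbb Z$, then $|\mathbb E_{y\bmod q}\,e((ay^2+ly)/q)|\le(2/q)^{1/2}$.
* **Five squares.** An integer $\ell\ge1$ has $O(\ell^{3/2})$ representations as a sum of five squares.

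### 4.1 Two lemmas

The first lemma follows the compactness argument of DeCorte and Pikhurko [7].

**Lemma 10.** *For each $\varepsilon>0$ there are $\kappa,h_0>0$ such that $\nu_f(s)\ge\kappa$ whenever $0\le f\le1$, $\int f\ge\mu+\varepsilon$ and $|s-t|\le h_0$.*

*Proof.* By (2), the functions $\nu_f$ with $0\le f\le1$ are uniformly Lipschitz. So it suffices to treat $s=t$. For the same reason, $f\mapsto\nu_f(t)$ is a uniform limit of quadratic forms with continuous kernels. It is therefore weakly continuous on the set of admissible $f$, which is weakly compact in $L^2$. It remains to show that $\nu_f(t)>0$ for each admissible $f$.

For some $a>0$, the set $E=\{f>a\}$ has measure greater than $\mu$. It therefore has density points $x,y$ with $x\cdot y=t$. The addition formula gives
$$\nu_f(t)=w(t)\int_{SO(n)}f(gx)f(gy)\,dg .$$
Let $g$ be uniform in the ball of radius $h$ about the identity. The map $g\mapsto gx$ is a submersion, so $gx$ lies within $O(h)$ of $x$ and has density $O(h^{1-n})$. Thus $\mathbb P(gx\in E)\to1$ as $h\to0$, and the same holds for $y$. So the integral is positive. ∎

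For an integer $P\ge1$ and $\xi\in\mathbb R/\mathbb Z$, define
$$H(\xi)=\min_{q\ge1}\big(q+P^2\|q\xi\|\big).$$
Then $H\ge1$, and $H\le2P$ by Dirichlet's theorem. Also $H(\xi)\le2H(\pm2\xi)$. The set $\{H\le y\}$ has measure at most $2y^2/P^2$. A dyadic summation gives, for $Y\ge1$,
$$P^2\int_0^1H^{-3}\,d\xi\ll1,\qquad P^2\int_{H>Y}H^{-3}\,d\xi\ll Y^{-1}. \tag{13}$$

**Lemma 11.** *Let $\mathcal V=\{u\in\mathbb Z^n:|u|^2=\ell\}$ and $\mathcal V'=\{v\in\mathbb Z^n:|v|^2=\ell'\}$, where $\ell,\ell'\le P^2$. If $|f|,|g|\le1$, then*
$$\Big|\sum_{u\in\mathcal V,\,v\in\mathcal V'}f(u)g(v)e(\xi\,u\cdot v)\Big|\ll P^{2n-4}H(\xi)^{-3}.$$

*Proof.* Write $H=H(\xi)$. We first show that, for functions on $\mathbb Z$ with $|f_1|,|g_1|\le1$,
$$\Big|\sum_{|x|,|y|\le P}f_1(x)g_1(y)e(\xi xy)\Big|\ll P^2H^{-1/2}. \tag{14}$$

Let $M$ be the number of integer pairs $(h,l)$ with $|h|\le2P$ and $|\xi h-l|\le1/(10P)$. Any two such pairs have determinant of absolute value at most $2/5$, so they are proportional. If $M=1$, then $M\le2P/H$. Otherwise the pairs are the multiples $i(q,l_0)$, $|i|\le i_0$, of one vector with $q\ge1$, and $i_0\ge1$. Then $q\le2P/i_0$ and $\|q\xi\|\le1/(10Pi_0)$, so $H\le3P/i_0$. In both cases $M\le9P/H$.

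Each arc of length $1/(10P)$ contains $\xi x$ for at most $M$ integers $|x|\le P$. Cut the circle into $10P$ such arcs. Using alternate arcs, the points $\xi x$ split into at most $2M$ families, each $1/(10P)$-separated. By Cauchy–Schwarz and the large sieve, the square of the sum in (14) is $\ll P\cdot MP^2\ll P^4/H$. This proves (14).

Two applications of Cauchy–Schwarz bound the fourth power of the sum in the lemma by $|\mathcal V|^2|\mathcal V'|^2\,\Xi$, where
$$\Xi=\sum_{u,u'\in\mathcal V}\ \sum_{v,v'\in\mathcal V'}e\big(\xi(u-u')\cdot(v-v')\big).$$
Detecting the four norm conditions by orthogonality gives $\Xi\le\int_{[0,1]^4}|G(\beta)|^n\,d\beta$, where
$$G(\beta)=\sum_{|x|,|x'|,|y|,|y'|\le P}e\big(\beta_1x^2+\beta_2x'^2+\beta_3y^2+\beta_4y'^2+\xi(x-x')(y-y')\big).$$
Fixing $x',y'$ and using (14), we get $|G|\ll P^4H^{-1/2}$.

Expanding the tenth moment shows that $\int|G|^{10}$ is at most the fourth power of the number of solutions of
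$$x_1^2+\dots+x_5^2=x_6^2+\dots+x_{10}^2,\qquad|x_i|\le P .$$
That number is $\ll P^8$, so $\int|G|^{10}\ll P^{32}$. Hence
$$\Xi\ll P^{4n-8}H^{-(n-10)/2}\le P^{4n-8}H^{-12}.$$
Finally, the five-squares bound gives $|\mathcal V|,|\mathcal V'|\ll P^{n-2}$. ∎

### 4.2 The graph

Fix $\varepsilon>0$, and take $\kappa,h_0$ from Lemma 10. Choose parameters in the following order.

* Choose an integer $D\ge2$ with $24c_n/D\le\varepsilon\kappa/16$. Put $Q_j=(D!)^j$ for $1\le j\le D$.
* Choose an integer $Y$, large in terms of the preceding quantities. Put $Q=Y!\,Q_D^2$.
* Choose $\theta\in(0,1/2)$, small in terms of all the preceding quantities.
* Let the integer $P$ tend to infinity.

Put
$$U=\{u\in\mathbb Z^n:(1-\theta)P^2\le|u|^2\le P^2\}.$$
Let $\ell\le P^2$ be an integer, and let $a\in[0,Q^2)$ be the residue of $P^2+Q^6-\ell$ modulo $Q^2$. The integer quotient is at least $Q^4\ge a^2$. By the four-square theorem there is $y\in\mathbb Z^4$ with
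$$P^2+Q^6-\ell=a+Q^2(a^2+|y|^2).$$
Set $z_\ell=(Qa+\frac1{2Q},\,Qy)\in\mathbb R^5$. Then
$$\ell+|z_\ell|^2=R^2:=P^2+Q^6+\frac1{4Q^2},\qquad|z_\ell-z_{\ell'}|^2\in Q^2\mathbb Z .$$
Thus the lifted points $\tilde u=(u,z_{|u|^2})$, $u\in U$, lie on the sphere of radius $R$ in $\mathbb R^{n+5}$.

Let $d$ be a multiple of $Q$ nearest to $2(1-t)P^2$. Define the integer
$$F(u,v)=|\tilde u-\tilde v|^2-d,$$
and join $u,v\in U$ when $F(u,v)=0$. After scaling by $d^{-1/2}$, this is a unit distance graph on a sphere of radius $R/\sqrt d$, which tends to $r$. For large $P$, one extra constant coordinate places it on $S^{n+5}(r')$.

Write $\hat u=u/|u|$. For large $P$ we have
$$F(u,v)\equiv|u-v|^2\pmod Q,\qquad F(u,v)/P^2=2(t-\hat u\cdot\hat v)+O(\theta), \tag{15}$$
with an absolute implied constant.

It suffices to show that, for large $P$, every independent set has fewer than $(\mu+2\varepsilon)|U|$ elements. Suppose instead that, for infinitely many $P$, there is an independent set $A\subset U$ with $|A|\ge(\mu+2\varepsilon)|U|$.

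### 4.3 Counting edges

For $h\in\mathbb Z^n$, define weights
$$W_j(h)=Q_j^{\,n-2}\,1[h\in Q_j\mathbb Z^n],\qquad W=\frac1D\sum_{j=1}^DW_j,$$
and put
$$\Sigma(\xi)=\frac1{|U|^2}\sum_{u,v\in A}W(u-v)\,e(\xi F(u,v)).$$
Since $A$ is independent, $\int_0^1\Sigma=0$.

Expand $W$ in its finite Fourier series, and split the sum according to $|u|^2$ and $|v|^2$. There are $\ll\theta^2P^4$ parts, and on each part $F(u,v)=-2u\cdot v+\text{const}$. Also $|U|\gg\theta P^n$ for large $P$. Lemma 11 therefore gives
$$|\Sigma(\xi)|\le C_1H(\xi)^{-3}. \tag{16}$$
Here and below, $C_1$ and $C_2$ depend only on $n$ and $D$. In particular, they do not depend on $Y$, $Q$ or $\theta$.

Define
$$\psi(\xi)=\sum_{a\bmod Q}\Big(1-\frac{P^2\|\xi-a/Q\|}{Y^2}\Big)_+,\qquad
\Phi(x)=\int_{-Y^2}^{Y^2}\Big(1-\frac{|y|}{Y^2}\Big)e(xy)\,dy .$$
The Fejér kernel $\Phi$ is nonnegative and Lipschitz, has integral 1, and concentrates at 0 as $Y\to\infty$. For large $P$ we have $0\le\psi\le1$ and, for every integer $F$,
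$$P^2\int_0^1\psi(\xi)e(\xi F)\,d\xi=Q\,1[Q\mid F]\,\Phi(F/P^2).$$
If $H(\xi)\le Y$, then $\xi$ is within $Y/P^2$ of a fraction whose denominator divides $Q$. In that case $\psi(\xi)\ge1-1/Y$. By (13) and (16),
$$P^2\Big|\int\psi\,\Sigma\Big|=P^2\Big|\int(1-\psi)\Sigma\Big|\le C_2/Y .$$

On $\mathcal G=(\mathbb Z/Q\mathbb Z)^n$, put
$$\omega_j(h)=W_j(h)\,Q\,1\big[Q\text{ divides }|h|^2\big],\qquad\omega=\frac1D\sum_{j=1}^D\omega_j .$$
Using (15), with $\theta$ small enough that its error term contributes at most $1/Y$, we obtain
$$\frac1{|U|^2}\sum_{u,v\in A}\omega(u-v)\,\Phi\big(2(t-\hat u\cdot\hat v)\big)\le\frac{C_2+1}Y .$$

As $P\to\infty$, the law of $(u\bmod Q,\hat u)$ for uniform $u\in U$ tends weakly to the uniform measure on $\mathcal G\times S$, by Riemann sums. Along a subsequence, the part of this law coming from $A$ also converges weakly. Its limit has a density $f_a(x)\in[0,1]$, for $(a,x)\in\mathcal G\times S$, with $\mathbb E_a\int f_a\ge\mu+2\varepsilon$. Therefore
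$$\mathbb E_{a,a'\in\mathcal G}\ \omega(a-a')\,\mathcal B(f_a,f_{a'})\le\frac{C_2+1}Y, \tag{17}$$
where
$$\mathcal B(f,g)=\iint f(x)\overline{g(y)}\,\Phi\big(2(t-x\cdot y)\big)\,d\sigma(x)\,d\sigma(y).$$

Since $w\le c_n$, Schur's test gives
$$|\mathcal B(g,g)|\le c_n\|g\|_2^2. \tag{18}$$
For $Y$ large in terms of $h_0$, Lemma 10 gives
$$\mathcal B(g,g)\ge\kappa/4\qquad\text{whenever }0\le g\le1\text{ and }\textstyle\int g\ge\mu+\varepsilon. \tag{19}$$

### 4.4 Removing the congruence condition

We show that the left side of (17) is at least $\varepsilon\kappa/16$. For $\phi\in(Q^{-1}\mathbb Z/\mathbb Z)^n$, write
$$\hat\omega_j(\phi)=\mathbb E_{h\in\mathcal G}\,\omega_j(h)e(\phi\cdot h),\qquad f_a=\sum_\phi\hat f_\phi\,e(\phi\cdot a).$$
By Parseval, $\sum_\phi\|\hat f_\phi\|_2^2\le1$. The left side of (17) equals
$$\frac1D\sum_{j=1}^D\sum_\phi\hat\omega_j(\phi)\,\mathcal B(\hat f_\phi,\hat f_\phi). \tag{20}$$

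Substitute $h=Q_jy$ and expand the divisibility condition in characters. This gives
$$\hat\omega_j(\phi)=\sum_{q\mid Q/Q_j^2}\ \sum_{l\in(\mathbb Z/q\mathbb Z)^\times}\mathbb E_{y\in\mathcal G}\ e\Big(\frac{l|y|^2}q+Q_j\phi\cdot y\Big).$$
Let $o_j(\phi)$ be the order of $Q_j\phi$. Translating $y$ by $q\mathbb Z^n$ shows that the inner average vanishes unless $o_j(\phi)$ divides $q$. When it does, the average has modulus at most $(2/q)^{n/2}$, by the Gauss sum bound.

*Terms with $o_j(\phi)>1$.* Here
$$|\hat\omega_j(\phi)|\le\sum_{q\ge o_j(\phi)}q\,(2/q)^{3}\le16/o_j(\phi).$$
If $o_j(\phi)\le D$, then $o_{j'}(\phi)=1$ for all $j'>j$. So for each $\phi$, at most one $j$ has $1<o_j(\phi)\le D$. By (18), all the terms with $o_j(\phi)>1$ contribute to (20) at most
$$c_n\Big(\frac8D+\frac{16}D\Big)\le\frac{\varepsilon\kappa}{16}$$
in absolute value.

*Terms with $o_j(\phi)=1$.* Here $\hat\omega_j(\phi)=\hat\omega_j(0)$. In the formula for $\hat\omega_j(0)$, the term $q=1$ equals 1 and the term $q=2$ vanishes. Hence
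$$\hat\omega_j(0)\ge1-\sum_{q\ge3}q\,(2/q)^{n/2}\ge\tfrac12 .$$
Let $f_a^j$ be the average of $f_{a'}$ over $a'\equiv a\pmod{Q_j}$. Then
$$\sum_{\phi:\ Q_j\phi=0}\mathcal B(\hat f_\phi,\hat f_\phi)=\mathbb E_a\,\mathcal B(f_a^j,f_a^j).$$
The functions $f_a^j$ take values in $[0,1]$, and their average integral is at least $\mu+2\varepsilon$. So at least an $\varepsilon$ fraction of them have integral at least $\mu+\varepsilon$. By (19) and the nonnegativity of $\Phi$, the last expectation is at least $\varepsilon\kappa/4$. These terms therefore contribute at least $\varepsilon\kappa/8$ to (20).

Thus (17) gives $\varepsilon\kappa/16\le(C_2+1)/Y$. This is false for large $Y$, because $C_2$ does not depend on $Y$. Hence $\iota(S^{n+5}(r'))\le\mu+2\varepsilon$ for every $\varepsilon>0$, and Theorem 4 follows. ∎

## 5. What remains open

We do not determine whether $\chi(\mathbb R^n)^{1/n}$ converges. By Theorem 1 and [5], all its limit points lie in
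$$\big[1+\sqrt2,\ 3\sqrt3/2\big]=[2.414\ldots,\ 2.598\ldots].$$
For spheres, the growth rate remains open exactly for $r>\sqrt3/2$, where it lies between $b(r)$ and the base (1).

## References

1. C. Bachoc, A. Passuello, A. Thiery, *The density of sets avoiding distance 1 in Euclidean space*, Discrete Comput. Geom. 53 (2015).
2. A. I. Bikeev, V. A. Voronov, A. M. Raigorodskii, *An improved upper bound on the chromatic number of the n-dimensional sphere*, arXiv:2610.32408.
3. H. F. Blichfeldt, *The minimum value of quadratic forms, and the closest packing of spheres*, Math. Ann. 101 (1929).
4. D. Cherkashin, V. Voronov, *On the chromatic number of 2-dimensional spheres*, Discrete Comput. Geom. 71 (2024); arXiv:2203.08666.
5. J. Davies, *Measurable obstructions for unmeasurable colourings*, arXiv:2610.12301.
6. J. Davies, *Colouring Euclidean spaces*, arXiv:2612.00608.
7. E. DeCorte, O. Pikhurko, *Spherical sets avoiding a prescribed set of angles*, Int. Math. Res. Not. 2016, no. 20.
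8. P. Frankl, R. M. Wilson, *Intersection theorems with geometric consequences*, Combinatorica 1 (1981).
9. A. Ibiapina, C. A. Gomes, A. Pio, S. Belo, E. Ferreira, *An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture*, arXiv:2610.27523.
10. H. Iwaniec, E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.
11. T. Keleti, M. Matolcsi, F. M. de Oliveira Filho, I. Z. Ruzsa, *Better bounds for planar sets avoiding unit distances*, Discrete Comput. Geom. 55 (2016).
12. O. A. Kostina, *On lower bounds for the chromatic number of spheres*, Math. Notes 105 (2019).
13. D. G. Larman, C. A. Rogers, *The realization of distances within sets in Euclidean space*, Mathematika 19 (1972).
14. L. Lovász, *Self-dual polytopes and the chromatic number of distance graphs on the sphere*, Acta Sci. Math. (Szeged) 45 (1983).
15. Á. Magyar, *On distance sets of large sets of integer points*, Israel J. Math. 164 (2008).
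16. P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, Proc. SODA 2012.
17. A. M. Raigorodskii, *On the chromatic number of a space*, Russian Math. Surveys 55 (2000).
18. A. M. Raigorodskii, *On the chromatic numbers of spheres in $\mathbb R^n$*, Combinatorica 32 (2012).
19. C. A. Rogers, *Covering a sphere with spheres*, Mathematika 10 (1963).
20. *A polynomial method over formal power series*, arXiv:2610.39460, §5.4.
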